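# Quadratic Gromov–Witten invariants of rational surfaces are Welschinger–Witt invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brugallé, Rau and Wickelgren conjectured a formula for the quadratic Gromov–Witten invariants of rational del Pezzo surfaces in terms of Welschinger invariants, and proved it in degree at least 6. We prove the conjecture. We also extend the invariants and the formula to blow-ups of the plane at any number of points, over any field. The proof is an algebraic form of Xujia Chen's method of lifting cobordisms through maps that are not relatively orientable.

## 1. Introduction

### Previous results

Write $c_1$ for the anticanonical class and $W(k)$ for the Witt ring of symmetric bilinear forms over a field $k$. Let $S$ be a $k$-rational del Pezzo surface, $D$ a divisor class, and $A_0$ an étale algebra of degree $n_0=c_1\cdot D-1$. Following Levine [Le], Kass, Levine, Solomon and Wickelgren consider

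$$Q_{S,D}(A_0)=\sum_f \operatorname{Tr}_{k(f)/k}\langle m(f)\rangle. \tag{1}$$

The sum runs over the rational curves of class $D$ through a general subscheme isomorphic to $\operatorname{Spec}A_0$. The *mass* $m(f)$ is the product, over the nodes of the curve, of the norms of the discriminants of the pairs of branches.

Suppose that $k$ is perfect of characteristic not 2 or 3, and that $S$ has degree at least 4, or degree 3 with $n_0\ne5$. Then the curves are nodal and (1) is independent of the points [KLSW1, Theorems 1–3]. Over a finite field, (1) is read after an extension of odd degree. Some cases in degree 2 are also treated there. The rank of (1) is the Gromov–Witten invariant, and its signature over $\mathbb R$ is the Welschinger invariant [We].

For an étale algebra $A$ of degree $n$, let $T_j(A)$ be the trace form of the étale algebra of $j$-element subsets of $\operatorname{Spec}A$. Put $\nu=\lfloor n/2\rfloor$, and define integer combinations $\beta_i$ of the $T_j$ by

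$$\sum_j T_j(A)z^j=\sum_{i=0}^{\nu}\beta_i(A)\,z^i(1+z^2)^{\nu-i}(1+z)^{n-2\nu}.$$

Let $k_\delta=k[x]/(x^2-\delta)$, with trace form $\theta(\delta)=\langle2,2\delta\rangle$. On a *multiquadratic* algebra $k_{\delta_1}\times\dots\times k_{\delta_\nu}\times k^{n-2\nu}$, the class $\beta_i$ is the $i$-th elementary symmetric function of the $\theta(\delta_j)$. So these are the classes $\beta_i$ of [BRW].

Now let $S$ be the blow-up of $\mathbb P^2$ along $\operatorname{Spec}A_1,\dots,\operatorname{Spec}A_r$, of degrees $n_1,\dots,n_r$. Let $D$ have degree $d$ and multiplicity $a_i$ along $\operatorname{Spec}A_i$. Brugallé, Rau and Wickelgren [BRW] show that there is a unique expression

$$\sum_{0\le j_i\le n_i/2} c_{j_0\dots j_r}\,\beta_{j_0}(A_0)\cdots\beta_{j_r}(A_r),\qquad c_{j_0\dots j_r}\in\mathbb Z, \tag{2}$$

whose signatures on all real algebras are the corresponding Welschinger invariants. This is the *Welschinger–Witt invariant* $VW_D$.

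**Conjecture** ([BRW, Introduction; see also Conjecture 5.14]). Let $k$ be perfect of characteristic not 2 or 3. If $S$ is del Pezzo, $n_1+\dots+n_r\le6$ and $(n_1+\dots+n_r,n_0)\ne(6,5)$, then $Q_{S,D}(A_0)=VW_D(A_0,\dots,A_r)$ in $W(k)$.

They prove this for at most three blown-up points, using tropical computations [JMPR] and the quadratic Abramovich–Bertram formula [BW]. Beyond that range, the anticanonical class is computed in [KLSW1]. A computation for rational cubic surfaces with $A_0$ split is announced in [BW, §2.3]. The authors of [BRW] also ask whether $VW_D$ counts curves for more blown-up points, and whether characteristics 2 and 3 can be included.

### New results

We treat point constraints as blown-up points of multiplicity one. Fix $d\ge3$ and put $n=3d-1$. A *weighted configuration* is a finite étale subscheme

$$Z=\operatorname{Spec}A=\bigsqcup_i\operatorname{Spec}A_i\subset\mathbb A^2\subset\mathbb P^2$$

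with weights $a_i\ge0$ such that $\sum n_ia_i=n$, where $n_i=\deg A_i$. Write $a(p)$ for the weight of a geometric point $p$. From now on put

$$X=\operatorname{Bl}_Z\mathbb P^2,\qquad D=dH-\sum_p a(p)E_p,$$

so that $c_1\cdot D=1$.

Call the configuration *admissible* if, geometrically, there are finitely many unpointed genus zero stable maps to $X$ of class $D$, and all have smooth domain. General configurations are admissible in every characteristic. So are those obtained by adding general points to any del Pezzo blow-up of the plane (§2).

To each admissible configuration we attach a nondegenerate symmetric bilinear form $q(Z,a)$, whose rank is the length of the moduli scheme (§3).

**Theorem A.** Fix $d$, the $n_i$ and the $a_i$.

1. There are integers $c_{j_0\dots j_r}$ such that $q(Z,a)$ equals (2) in $W(k)$, for every field $k$ and every admissible configuration over $k$.

Suppose moreover that some point has weight 1. Then:

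2. If all the curves are immersed in $X$, then $q(Z,a)=\sum_f\operatorname{Tr}_{k(f)/k}\langle m(f)\rangle$ in $W(k)$.
3. The expression in part 1 is the Welschinger–Witt invariant.

**Corollary B.** The conjecture of Brugallé, Rau and Wickelgren is true.

Theorem A has no restriction on the number of points or on the field. Outside the range of [KLSW1], even the invariance of the count is new. If no weight equals 1, part 1 still holds, but we do not identify its coefficients with symplectic invariants. We make no claim about surfaces that are not $k$-rational.

### Method

We use two ideas from Chen's proof of Solomon's relations [Ch].

The first is that of a *Steenrod pseudocycle*, which builds on [So]. A relative orientation need only extend over some of the nodal strata, provided that the others have image of codimension two. We apply this with the blown-up points as the moving parameters (§4).

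The second is to *lift a cobordism* through a map that is not relatively orientable. The lifted relation acquires a correction that doubly covers the locus where the orientation fails. Our cobordism is the line of algebras $k_\delta$, and the correction is a transfer from the double cover $\sqrt\delta$ (§5).

The orientation is constructed over $\mathbb Z$, which forces the coefficients to be integers (§6). The use of Serre's splitting principle and of ramification at primes follows [BRW].

## 2. Preliminaries

### Witt rings

A *form* is a nondegenerate symmetric bilinear form on a finite locally free module. We use the following standard facts.

**(W1)** For a discrete valuation ring $R$, the map $W(R)\to W(\operatorname{Frac}R)$ is injective. Its image, the *unramified* classes, is the kernel of the second residue [MH, Ch. IV, §3]. This holds even when 2 is not invertible. By induction on dimension, two forms over a regular local ring that are Witt equivalent over the fraction field are Witt equivalent over the residue field.

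**(W2)** Purely transcendental extensions induce injections on $W$, as do extensions of odd degree in characteristic not 2. In characteristic zero, a class in $W(k(\mathbb A^N))$ that is unramified at every codimension one point of $\mathbb A^N$ comes from $W(k)$. This follows from Milnor's exact sequence [La, Ch. IX] by induction on $N$.

**(W3)** A class in $W(\mathbb Q)$ that is unramified at every prime is an integer [MH, Ch. IV, §2].

**(W4)** (Serre [GMS, Theorem 29.1].) Let $\operatorname{char}k\neq2$. A natural transformation from étale algebras of a fixed degree to $W$, on field extensions of $k$, vanishes if it vanishes on multiquadratic algebras. The same holds for tuples of algebras, by treating one variable at a time.

### Rational curves on blow-ups

The next lemma uses specialization to a cubic, an idea of Kollár and of Caporaso–Harris (see [GP]). It holds in every characteristic. "Generic" refers to a geometric generic point.

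**Lemma 1.**

(a) Let $X_0$ be a del Pezzo surface, or the blow-up of $\mathbb P^2$ at a point and an infinitely near point. In the second case let $\Gamma$ be its $(-2)$-curve. On the blow-up of $X_0$ at generic points, every rational curve $C\ne\Gamma$ has $c_1\cdot C\ge1$. Each class of anticanonical degree 1 contains finitely many rational curves.

(b) Let $(p_1,\dots,p_s)$ be the generic point of an irreducible hypersurface in $(\mathbb P^2)^s$. On the blow-up at these points, every rational curve has $c_1\cdot C\ge0$.

*Proof.* We may take the ground field algebraically closed and uncountable. Suppose a surface has a smooth anticanonical curve $\Xi$ of genus one. An effective cycle $C$ with rational components does not contain $\Xi$. Hence $c_1\cdot C\ge0$, and equality forces $\mathcal O(C)|_\Xi$ to be trivial. Rational curves specialize to such cycles.

(a) The surface $X_0$ has such a curve $\Xi$; for del Pezzo surfaces in positive characteristic see [KN, Theorem 1.4]. Specialize the generic points to points of $\Xi$ that are linearly independent in $\operatorname{Pic}\Xi$ modulo the image of $\operatorname{Pic}X_0$. If $c_1\cdot C\le0$, it follows that $c_1\cdot C=0$ and that the class of $C$ comes from $X_0$. This forces $C=\Gamma$.

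A positive-dimensional family of rational curves with $c_1\cdot C=1$ would have a member through a further generic point. Blowing up that point contradicts what we just proved.

(b) The points are distinct, since the diagonals have codimension two. Let $\Xi$ be a smooth cubic. It suffices to show that the hypersurface meets $\Xi^s$ outside the diagonals. Suppose it does not.

Its equation has degree $e>0$ in some factor, say the first. Fix $p_2,\dots,p_s\in\Xi$ so that $H,p_2,\dots,p_s$ are linearly independent in $\operatorname{Pic}\Xi$. Restricting the equation to the first factor gives $eH\sim\sum_{j\ge2}e_jp_j$, a contradiction. ∎

The stack of stable maps is proper over any base [AO], so admissibility is an open condition. In the del Pezzo case of (a), a stable map of anticanonical degree 1 has exactly one nonconstant component. By stability it has no other component. This proves the claims about admissibility in §1.

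## 3. An orientation over the integers

### The mass

Let $f:C\to X$ be a family of birational immersions from smooth genus zero curves to smooth surfaces. The complement of the diagonal in $C\times_XC$ is closed, has finite fibres, and is locally cut out in the relative square of $C$ by two equations. So it is finite and flat over the base.

Exchanging the two points makes it an étale double cover of a finite flat scheme $\Sigma$. Define $m(f)$ to be the norm from $\Sigma$ of the discriminant of this cover. It is a rank one form and commutes with base change.

Over a field, $m(f)$ is the product of the norms of the discriminants of the pairs of branches, each raised to the intersection multiplicity of the pair. For nodal curves it is the mass in (1). We write $m_{\mathbb P^2}$ or $m_X$ to specify the target.

### Plane curves

Let $\mathfrak M$ be the stack over $\mathbb Z$ of nodal genus zero curves. Let $\mathfrak N$ be the stack of degree $d$ maps from such curves to $\mathbb P^2$, with no stability condition. Both are smooth.

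For a family $\pi:C\to T$ with a map $f$ to some target, and a perfect complex $V$ on that target, write $\lambda(V)=\det R\pi_*Lf^*V$. Put

$$\Lambda=\omega_{\mathfrak N}\otimes\lambda(\omega_{\mathbb P^2})=\omega_{\mathfrak M}\otimes\lambda(T_{\mathbb P^2})^{-1}\otimes\lambda(\omega_{\mathbb P^2}).$$

Let $\mathcal N\subset\mathfrak N$ be the open subscheme of birational maps with smooth domain. Its tangent space at $f$ is $H^0(N_f)$, where $N_f=f^*T_{\mathbb P^2}/T_C$. Wedging with $df$ gives a map

$$H^0(N_f)\longrightarrow H^0(\omega_C\otimes f^*\omega_{\mathbb P^2}^{-1})=H^1(f^*\omega_{\mathbb P^2})^\vee \tag{3}$$

between spaces of dimension $n$. Its determinant is a section $\tau$ of $\Lambda|_{\mathcal N}$, which vanishes exactly where $f$ is not an immersion.

The next lemma is an integral version of the comparison between cusps and discriminants in [KLSW2].

**Lemma 2.** There is a line bundle $L$ on $\mathfrak N$ with an isomorphism $\Lambda\cong L^2$. For every birational immersion $f:\mathbb P^1_k\to\mathbb P^2_k$ of degree $d$, the square class of $\tau(f)$ is then $\pm m_{\mathbb P^2}(f)$, with a sign independent of $f$ and $k$.

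*Proof.* Outside codimension two, the anticanonical embedding identifies $\mathfrak M$ with the quotient by $\mathrm{PGL}_3$ of the space of reduced conics in $\mathbb P^5$. We have $\omega_{\mathbb P^5}=\mathcal O(-6)$, the singular conics form an invariant cubic hypersurface, and $\mathrm{PGL}_3$ has no nontrivial characters. Hence $\omega_{\mathfrak M}$ is a square.

In $K_0(\mathbb P^2_{\mathbb Z})=\mathbb Z[\eta]/\eta^3$, with $[\mathcal O(1)]=1+\eta$, we have

$$[T]-[\omega]+[\mathcal O]=3(1+\eta)-(1+\eta)^{-3}=2+6\eta-6\eta^2.$$

This is divisible by 2, and $\lambda(\mathcal O)$ is trivial. So $\Lambda$ is a square.

Let $U\subset\mathbb A^{3d+3}_{\mathbb Z}$ be the space of triples of binary forms that define birational morphisms. Base points occur in codimension 2, and $e$-fold covers occur in codimension $(e-1)(3d/e-2)\ge2$. After trivializing $L$ on $U$, the section $\tau$ is therefore a polynomial over $\mathbb Z$.

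Ramification at a given point of $\mathbb P^1$ is an irreducible condition of codimension 2, in every characteristic. So the non-immersions form an irreducible proper subset of each fibre of $U$. Thus $\tau=\pm P^e$ for some irreducible primitive polynomial $P$. The rank one forms on $U[1/P]$ are $\langle\pm1\rangle$ and $\langle\pm P\rangle$. It remains to find one arc along which both $\tau$ and $m$ have odd valuation.

Choose a separable $h\in\mathbb Q[t]$ of degree $d-3$ with $h(0)=1$, and put

$$f_\epsilon(t)=\bigl(t^2h(t),\,(t^3+\epsilon t)h(t)\bigr).$$

The map $f_0$ is birational, and its only ramification point is $t=0$. At $\epsilon=0$, the kernel of (3) is spanned by the torsion section represented near $0$ by $f_0'/t$. The cokernel is detected by evaluation at $0$. Since $f_\epsilon'(0)\wedge(2,0)=-2\epsilon$, the section $\tau$ vanishes to order one.

Pairs of points with the same image and distinct limits contribute units to $m(f_\epsilon)$. Any other pair tends to $(0,0)$. Near there, use the coordinates $e_1=t+t'$ and $e_2=tt'$. The two divided-difference equations have linear parts $e_1-h'(0)e_2$ and $\epsilon-e_2$. So there is exactly one such pair, and its discriminant is $e_1^2-4e_2=-4\epsilon+O(\epsilon^2)$. Hence $m$ has odd valuation. ∎

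### The form $q$

Let $Y$ parametrize pairs $(f,G)$, where $f\in\mathcal N$ and $G\subset C$ is an effective divisor of degree $n$ with $f(G)\subset\mathbb A^2$. It is smooth of relative dimension $2n$ over $\mathbb Z$. Let $\mathcal A=\pi_*\mathcal O_G$.

The form $dx\wedge dy$ gives an exact sequence

$$0\to f^*\omega_{\mathbb P^2}\to f^*\omega_{\mathbb P^2}(G)\to\mathcal O_G(G)\to0. \tag{4}$$

The middle term has degree $-1$, so it has no cohomology. The relative tangent bundle of $Y\to\mathcal N$ is $\pi_*\mathcal O_G(G)$. Therefore $\omega_Y\cong\Lambda\cong L^2$.

Let $Z\subset\mathbb A^2_T$ be a finite flat local complete intersection with a *frame*, meaning a basis of its conormal sheaf. Lift the frame locally to equations $(\varphi,\psi)$ of $Z$. The condition $G\subset f^{-1}(Z)$ is then the vanishing of the section $(\varphi\circ f,\psi\circ f)$ of the rank $2n$ bundle $\mathcal A^{\oplus2}$ on $Y_T$.

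Let $M$ be an open and closed part of this zero scheme that is finite over $T$. Then $M$ is a flat local complete intersection over $T$, and adjunction gives

$$\omega_{M/T}\cong\omega_Y\otimes(\det\mathcal A)^2\cong(L\otimes\det\mathcal A)^2. \tag{5}$$

The duality trace of $M/T$ therefore defines a form $b(M)$ on the direct image of $(L\otimes\det\mathcal A)|_M$, as in Scheja–Storch [SS]. It commutes with base change. Changing the frame by a matrix $g$ multiplies (5), modulo squares, by $\operatorname{Nm}_{G/M}(\det g\circ f)$.

For a weighted configuration, use the frame $(dx,dy)$. Let $M(Z,a)$ be the part on which $G$ has degree $a(p)$ over each point $p$.

If the configuration is admissible, then $G=f^{-1}(Z)$ on $M(Z,a)$. Otherwise, attaching covers of exceptional curves to the strict transform of $f$ would give a reducible stable map of class $D$. Conversely, a map of class $D$ with smooth domain is birational, since $c_1\cdot D=1$. By the universal property of the blow-up, $M(Z,a)$ is the space of stable maps of class $D$. In particular it is finite over the base. Define

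$$q(Z,a)=\Bigl\langle\prod_i\operatorname{disc}(A_i)^{a_i}\Bigr\rangle\cdot b(M(Z,a)). \tag{6}$$

This makes sense for admissible families over any base.

**Lemma 3.** The sign of the isomorphism $\Lambda\cong L^2$ can be chosen so that the following holds. If an admissible configuration in characteristic zero has all its curves immersed *in the plane*, then $q(Z,a)=\sum_f\operatorname{Tr}_{k(f)/k}\langle m_X(f)\rangle$.

*Proof.* Here $G=f^{-1}(Z)$ is étale. Also $C\cong\mathbb P^1$, since $C$ carries a line bundle of degree $-1$. The derivative of the defining section maps the first of the sequences

$$0\to H^0(T_C|_G)\to T_{(f,G)}Y\to H^0(N_f)\to0,$$

$$0\to H^0(T_C|_G)\to H^0(f^*T_{\mathbb P^2}|_G)\to H^0(N_f|_G)\to0$$

to the second, by the identity on the left and by restriction on the right. Restriction is bijective because $\deg N_f=n-1$. So $M$ is étale, and $f$ contributes $\operatorname{Tr}\langle J\rangle$ to $b(M)$, where $J$ is the square class of the Jacobian under (5).

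Serre duality and (4) identify the target of (3) with $H^0(\omega_C|_G)$ by restriction. Thus (3) becomes restriction to $G$ followed by $dx\wedge dy\,(df,\cdot)$ at each point. Over a splitting field, the Jacobian is therefore $\pm\tau\otimes(e_1\wedge\dots\wedge e_n)^2$, where the $e_j$ are the primitive idempotents of $\mathcal A$ and the sign depends only on $n$. By Lemma 2, a suitable choice of sign gives

$$J=m_{\mathbb P^2}(f)\operatorname{disc}(G).$$

Blowing up $p$ lowers by one the intersection multiplicity of each pair of branches through $p$. So $m_{\mathbb P^2}(f)=m_X(f)\operatorname{disc}(G^{(2)})$, where $G^{(2)}$ is the scheme of ordered pairs of distinct points of $G$ with the same image. Finally,

$$\operatorname{disc}(G^{(2)})=\operatorname{disc}(G)\prod_i\operatorname{disc}(A_i)^{a_i}.$$

To see this, compare sign characters on $\prod_iS_{a_i}\wr S_{n_i}$. A transposition within one fibre of $G\to Z$ is odd on both $G$ and $G^{(2)}$. An exchange of two fibres of size $a_i$ is even on $G^{(2)}$, has sign $(-1)^{a_i}$ on $G$, and is odd on $\operatorname{Spec}A_i$. Substituting into (6) proves the lemma. ∎

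We fix this sign from now on.

## 4. Invariance

When the configuration moves, the curves can acquire multiply covered components of anticanonical degree zero. The next lemma handles these without any transversality. It uses the self-duality of the Koszul complex, as in the theory of quadratic Euler numbers [BaW].

**Lemma 4.** Let $R$ be a discrete valuation ring, essentially of finite type over a field of characteristic zero, with fraction field $F$. Let $\mathcal Y/R$ be a smooth proper Deligne–Mumford stack of relative dimension $e$ with projective coarse space. Let $\mathcal Z$ be the zero locus of a section of a rank $e$ bundle $V$. Assume that:

- $\mathcal Z_F$ is finite with trivial stabilizers;
- $N=\omega_{\mathcal Y/R}\otimes\det V$ has a square root $L_0$ on $\mathcal Z$.

Then the form on $H^0(\mathcal Z_F,L_0)$ given by the duality trace is unramified over $R$.

*Proof.* Since 2 is invertible, the square root extends uniquely to every infinitesimal neighbourhood of $\mathcal Z$. This gives a square root $\widehat L_0$ of $\widehat N$ on the formal completion.

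Let $K$ be the Koszul complex of the section. Regard $\mathcal K=K\otimes\widehat L_0$ as a complex of $\mathcal O_{\mathcal Y}$-modules on the étale site. The cohomology of $K$ is killed by the ideal of $\mathcal Z$, so completion does not change $K$ up to quasi-isomorphism. Exterior multiplication gives a pairing

$$\mathcal K\otimes\mathcal K\to K\otimes\widehat N\simeq K\otimes N\to\omega_{\mathcal Y/R}[e].$$

Étale locally the square root is trivial, and this is the usual Koszul pairing. So $\mathcal K$ is a perfect complex and the pairing is perfect.

Let $c$ be the map to the coarse space. Then $c_*\omega_{\mathcal Y/R}$ is the relative dualizing sheaf, and $c_*$ commutes with duality. Indeed, on a local quotient chart this is duality for a finite map, followed by the exact functor of invariants. Grothendieck duality on the projective coarse space now gives

$$P\cong R\operatorname{Hom}_R(P,R),\qquad P=R\Gamma(\mathcal Y,\mathcal K).$$

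The universal coefficient sequence

$$0\to\operatorname{Ext}^1(H^1P,R)\to H^0P\to\operatorname{Hom}(H^0P,R)\to0$$

shows that $H^0P/\text{torsion}$ is a unimodular lattice. Over $F$ the section is regular, so $\mathcal K_F\simeq L_0|_{\mathcal Z_F}$. The pairing there is the given form, up to an overall sign. ∎

**Proposition 5.** In characteristic zero, the Witt class of $q(Z,a)$ depends only on the weighted algebra $(A,a)$. The resulting class $Q(A,a)$ commutes with field extension.

*Proof.* Configurations with algebra $A$ form an open subset of the affine space $B=\operatorname{Res}_{A/k}\mathbb A^2$, with complement of codimension at least two. By (W1) and (W2), it suffices to show that the generic form is unramified over the local ring $R$ of each codimension one point of $B$. We may assume all $a(p)<d$, since otherwise there are no curves.

*Step 1: a presentation as a zero locus.* Use coordinates $(u:v:w)$ with $x=u/w$ and $y=v/w$. For $p=(x_p,y_p)$ put $U_p=u-x_pw$ and $V_p=v-y_pw$. Then $X_R$ is the complete intersection

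$$U_p\mu_p-V_p\kappa_p=0\qquad(p\in Z)$$

in $\mathbb P^2\times\operatorname{Res}_{A/k}\mathbb P^1$. Here $(\kappa_p:\mu_p)$ are coordinates on the $p$-th line, whose hyperplane bundle we call $F_p$. All direct sums over $p$ below descend to $R$.

Let $\mathcal Y$ be the stack of genus zero stable maps to this product, of degrees $d$ and $d-a(p)$. The product is geometrically homogeneous, so $\mathcal Y$ is smooth and proper with projective coarse space [FP]. The stack $\mathcal Z$ of stable maps to $X_R$ of class $D$ is the zero locus of a section of

$$V=\bigoplus_p\pi_*f^*(H\otimes F_p).$$

The rank of $V$ and the relative dimension of $\mathcal Y$ both equal $\sum_p(2d-a(p)+1)$.

*Step 2: the square root.* Put $E=\sum E_p$. On $X$ there are exact sequences

$$\begin{aligned}
&0\to\mathcal O(E_p)\to H^{\oplus2}\to H\otimes F_p\to0, &&0\to F_p\to H\to\mathcal O_{E_p}\to0,\\
&0\to\mathcal O\to\mathcal O(E_p)\to\mathcal O_{E_p}(E_p)\to0, &&0\to\omega_{\mathbb P^2}\to\omega_X\to\mathcal O_E(E)\to0.
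\end{aligned} \tag{7}$$

Here $w$ and $dx\wedge dy$ trivialize $H$ and $\omega_{\mathbb P^2}$ near $E$. Together with the Euler sequences of the lines, these give isomorphisms on $\mathcal Z$:

$$\begin{aligned}
\omega_{\mathcal Y}\otimes\det V
&\cong\omega_{\mathfrak N}\otimes\bigotimes_p\lambda(F_p)^{-2}\otimes\lambda(H\otimes F_p)\\
&\cong\omega_{\mathfrak N}\otimes\lambda(\mathcal O_E)^2\otimes\lambda(\mathcal O_E(E))^{-1}\\
&\cong\bigl(L\otimes\lambda(\mathcal O_E)\bigr)^2\otimes\lambda(\omega_X)^{-1}.
\end{aligned} \tag{8}$$

For nonsplit $A$, apply $\lambda$ to the direct sums over $p$. The constant line $\det A$ then occurs twice and cancels.

By Lemma 1(b), each component of each map in $\mathcal Z$ has nonnegative anticanonical degree. These degrees sum to 1. So $f^*\omega_X$ has degree $-1$ on one component and degree $0$ on the others. On a tree of rational curves such a bundle has no cohomology. Hence $\lambda(\omega_X)$ is canonically trivial on $\mathcal Z$, and (8) supplies the square root required by Lemma 4.

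*Step 3: comparison with (5).* The generic fibre of $\mathcal Z$ is $M(Z,a)$. After splitting $A$, both of its presentations come from a third one. The unknowns are:

- a map $f\in\mathcal N$;
- line bundles $\mathcal E_p$ of degree $a(p)$ on its domain;
- sections $\sigma_p$ of $\mathcal E_p$, and sections $\kappa_p,\mu_p$ of $f^*H\otimes\mathcal E_p^{-1}$.

The equations are $(U_p,V_p)=\sigma_p\cdot(\kappa_p,\mu_p)$.

These equations are linear in $\sigma_p$. Eliminating $\sigma_p$ through the first sequence of (7) gives the presentation in $\mathcal Y$.

They are also linear in $(\kappa_p,\mu_p)$. Eliminating these through two copies of the second sequence gives the presentation in $Y$, with $G=\sum\operatorname{div}\sigma_p$ and frame $(dx,dy)$. The third sequence computes the tangent space to the divisors, and the fourth is (4).

Linear elimination cancels a subbundle of the equations against an equal bundle of unknowns. It respects the adjunction isomorphism up to a sign depending only on ranks. So (8) restricts to (5) up to one overall sign.

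Lemma 4 now shows that $b(M(Z,a))$ is unramified. The factor in (6) is a constant of $k$, so $q$ is unramified too. ∎

## 5. The lifted cobordism

Let $k$ have characteristic zero. Fix a weighted algebra $A'$ of total weight $n-2a$, where now $a\ge0$ is an integer. Define:

- $Q(\delta)$, the invariant of $k_\delta\times A'$ with weight $a$ on $k_\delta$;
- $Q_j\in W(k)$, the invariant of $k\times k\times A'$ with weights $a+j$ and $a-j$ on the first two factors.

**Proposition 6.** For every $\delta\in k^\times$,

$$Q(\delta)=Q_0+(2-\theta(\delta))\sum_{j=1}^a(-1)^jQ_j. \tag{9}$$

For del Pezzo surfaces under the hypotheses of [BW], this is a case of their quadratic Abramovich–Bertram formula. We need it for arbitrary blow-ups, and our proof is different.

*Proof.* Let $\delta$ be the coordinate on $\mathbb A^1$. Let $Z'$ be the universal configuration over $B'=\operatorname{Res}_{A'/k}\mathbb A^2$, and consider

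$$Z=\{x^2-\delta=y=0\}\sqcup Z'.$$

Frame the first part by $(x^2-\delta,y)$, which is still a frame at $\delta=0$. Let $M^\natural$ be the space of pairs $(f,G)$ with $G\subset f^{-1}(Z)$, where $G$ has total degree $2a$ over the first part and the prescribed degrees over $Z'$.

*Step 1: finiteness.* We claim that $M^\natural$ is finite over the local ring of $\mathbb A^1\times B'$ at the generic point of each closed fibre over $\mathbb A^1$. Away from $\delta=0$, Lemma 1(a) shows that every distribution of the weights is admissible, which proves the claim there.

At $\delta=0$, let $\widetilde X$ be the blow-up at the origin, at the horizontal infinitely near point, and at $Z'$. The ideal of $Z$ pulls back to the ideal of the relative canonical divisor of $\widetilde X\to\mathbb P^2$. So for $(f,G)$ in the special fibre, the strict transform of $f$ has anticanonical degree $3d-\deg f^{-1}(Z)\le1$. By Lemma 1(a), $G=f^{-1}(Z)$, and there are finitely many such $f$. Thus $M^\natural$ is quasi-finite.

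For properness, use the valuative criterion and adjoin $\sqrt\delta$. Blowing up the two sections $(\pm\sqrt\delta,0)$ in succession, and $Z'$, gives a smooth family with special fibre $\widetilde X$. A point of the generic fibre of $M^\natural$ has a stable limit in $\widetilde X$ of anticanonical degree 1.

By Lemma 1(a), this limit has one component mapping birationally onto a curve other than $\Gamma$. All other components are contracted or map to $\Gamma$. So the limit in the plane is a birational map of degree $d$ from a smooth curve. The divisor $G$ also has a limit, and the condition $G\subset f^{-1}(Z)$ is closed. This proves the claim.

*Step 2: the generic fibre.* Over $k(B')(\delta)$, the scheme $M^\natural$ is a disjoint union. One part has weights $(a,a)$. For each $1\le j\le a$ there is a part with weights $(a+j,a-j)$, which is a scheme over the quadratic extension given by $\sqrt\delta$.

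Our frame differs from $(dx,dy)$ by a matrix of determinant $2x$. Its norm on the $j$-th part, including $j=0$, is

$$(2\sqrt\delta)^{a+j}(-2\sqrt\delta)^{a-j}=(-1)^{a-j}(4\delta)^a.$$

For $j=0$, the factor $(4\delta)^a$ is exactly the factor $\operatorname{disc}(k_\delta)^a$ in (6). For $j>0$, Proposition 5 identifies the count over the quadratic extension with the constant $Q_j$. Its transfer is $\theta(\delta)Q_j$, and $\langle\delta\rangle\theta(\delta)=\theta(\delta)$.

Let $\Delta\in k^\times$ be the contribution of $A'$ to the factor in (6). We obtain

$$\langle(-1)^a\Delta\rangle\, b(M^\natural)=Q(\delta)+\theta(\delta)\sum_{j=1}^a(-1)^jQ_j. \tag{10}$$

The same computation holds at each nonzero value of $\delta$.

*Step 3: constancy.* The right side of (10) is a class in $W(k(\delta))$. By Step 1, its residue at each closed point of $\mathbb A^1$ vanishes after a purely transcendental extension. So it is unramified, and hence constant by (W2). Specialize by (W1) to the given value of $\delta$ and to $\delta=1$. Since $Q(1)=Q_0$ and $\theta(1)=2$, this gives (9). ∎

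## 6. Proofs of the main results

### Theorem A, part 1

*Split algebras.* Take $A=\mathbb Q^s$. The form $q$ is defined on the admissible open subset of $\mathbb A^{2s}_{\mathbb Z}$. By Lemma 1, this subset contains the generic point of the fibre over every prime $p$, including 2 and 3.

So the residue of $Q(A,a)\in W(\mathbb Q)$ at $p$ vanishes in $W(\mathbb F_p(\mathbb A^{2s}))$, and hence in $W(\mathbb F_p)$. By (W3), $Q(A,a)$ is an integer.

*Multiquadratic algebras.* Apply (9) to one quadratic factor at a time. By induction, $Q(A,a)$ is a polynomial in the classes $\theta(\delta_j)$, of degree at most one in each. Its coefficients are integers independent of the field.

Such a polynomial is determined by its values at $\theta(\delta_j)\in\{0,2\}$, which are signatures over $\mathbb R$. Since $Q$ depends only on the weighted algebra, the polynomial is symmetric in the variables belonging to each $A_i$. It therefore has the form (2).

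*All algebras in characteristic zero.* Both $Q$ and (2) commute with field extension, and they agree on multiquadratic algebras. By (W4) they agree everywhere.

*Positive characteristic.* Let $O$ be a Cohen ring of $k$, so $O$ is a complete discrete valuation ring of characteristic zero with residue field $k$. Lift the algebras $A_i$ and the coordinates of $Z$ to $O$. The lifted configuration is admissible, since admissibility is open. Both $q$ and (2) define classes in $W(O)$, and they agree over $\operatorname{Frac}O$. By (W1) they agree over $k$. ∎

### Theorem A, part 2

An immersed curve of class $D$ has normal bundle $\mathcal O(-1)$, so $M(Z,a)$ is étale. Let $O=k$ in characteristic zero, and let $O$ be a Cohen ring otherwise. Lift $A$ to $O$, and let $R$ be the local ring of $\operatorname{Res}_{A/O}\mathbb A^2$ at the given configuration.

Over $R$, the moduli scheme is finite étale and its curves are immersed. So the transfer of the mass is a form over $R$. By (W1), it suffices to compare this form with $q$ at the generic configuration, which has characteristic zero. By Lemma 3, it suffices to show that the curves there are transverse to all the $E_p$, since they are then immersed in the plane.

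Work geometrically. Let $p_1$ have weight 1, so that transversality to $E_{p_1}$ is automatic. Let $X'$ be the blow-up at the other points. Moving $p_1$ gives a family $C_T\to T$ of immersed curves in $X'$, with $T$ étale over $X'$. Their normal bundles have degree zero.

A motion of $p_1$ transverse to the curve gives a section of the normal bundle that is nonzero at $p_1$, and hence nowhere zero. So $C_T\to X'$ is smooth. The preimage of each $E_p$ is therefore reduced. In characteristic zero its generic fibres over $T$ are étale, which is the required transversality. ∎

### Theorem A, part 3

Let $S$ be the blow-up at $A_1,\dots,A_r$, and regard $A_0$, of weight 1, as the point constraints. Since some weight is 1, Göttsche and Pandharipande [GP, Theorem 4.1 and Lemma 4.3] show the following for general complex configurations. The stable maps to $S$ through the constraints are finite in number, are immersions of $\mathbb P^1$, and pass simply through each constraint.

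For any real algebras $A_i$, the real configurations are Zariski dense. So we may choose an admissible one with these properties. By part 2, the signature of $q$ is the sum of the signs of $m(f)$ over the real curves.

The sign of $m(f)$ is $(-1)^\ell$, where $\ell$ is the total intersection multiplicity of pairs of complex conjugate branches. Modulo 2, this is the number of solitary nodes of a small real nodal perturbation. The curves are regular, since their normal bundles on $X$ are $\mathcal O(-1)$. So the signature is the Welschinger invariant.

These signatures characterize the Welschinger–Witt invariant among the expressions (2). ∎

### Corollary B

Suppose first that $d\le2$ or $n_0=0$. There is then at most one curve, and it is a line, a conic or a $(-1)$-curve. It is smooth on $S$, so it has mass 1, and its existence depends only on the class. Both sides of the conjecture are the same constant, 0 or 1.

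Now let $d\ge3$ and $n_0\ge1$. By (W2), we may replace a finite ground field by a large extension of odd degree. Choose general constraints on $S$, and a line at infinity that avoids all the points. The resulting weighted configuration is admissible by Lemma 1(a).

The curves in (1) are nodal and pass simply through the constraints. So they lift to immersed curves on $X$ with the same masses. By Theorem A, (1) equals $q(Z,a)$, which equals the Welschinger–Witt invariant. ∎

## 7. Consequences

The rank of $q$ is constant by flatness, and equals the Gromov–Witten invariant $N$. In characteristic not 2, a form is determined by its rank and its Witt class. So when some weight is 1, Theorem A determines the form itself from Gromov–Witten and Welschinger invariants. These are computed by the recursions of [GP] and by Solomon's relations [Ch, HS].

For instance, suppose all the points are rational, and let $w$ be the totally real Welschinger invariant. Then

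$$q\cong\tfrac{N+w}2\,\langle1\rangle+\tfrac{N-w}2\,\langle-1\rangle .$$

For an example outside the range of [KLSW1], take sextics with double points along an étale algebra $A$ of degree 8, passing through one further point. This is the class $-2K$ on a del Pezzo surface of degree 1. Here $N=90$, and the Welschinger invariants for $0,\dots,4$ conjugate pairs of double points are $46,30,18,10,6$ [Br]. Hence the Witt class is $6+2\beta_1(A)+\beta_2(A)$. Over every field of characteristic not 2,

$$q\cong 2\langle1\rangle+2\,T_1(A)+T_2(A)+22\,\langle1,-1\rangle .$$
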